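\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Prim}{\operatorname{Prim}}
\newcommand{\one}{\mathbf 1}
\newcommand{\Pa}{\mathrm P}
\newcommand{\Co}{\mathrm C}
\newenvironment{PROOF}{\par\noindent{\sc Proof:}}{\hspace*{\fill}$\square$\par\medskip}
\newtheorem{LEMMA}{Lemma}[section]
\newtheorem{PROPOSITION}[LEMMA]{Proposition}
\newtheorem{THEOREM}[LEMMA]{Theorem}
\newtheorem{COROLLARY}[LEMMA]{Corollary}
\newtheorem{DEFINITION}[LEMMA]{Definition}
\newtheorem{REMARK}[LEMMA]{Remark}
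\numberwithin{equation}{section}

\title{Bicontinuity of the Dixmier Map and\\
Ideals of Star Products on\\ Duals of Solvable Lie Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every finite-dimensional solvable Lie algebra $\g$ over an
algebraically closed field of characteristic zero the Dixmier map
$\g^*/G\to\Prim U(\g)$ is a homeomorphism. Hence the Poisson prime ideals of
$S(\g)$ and the prime ideals of $U(\g)$ form isomorphic ordered sets. We obtain
this from a stronger statement: up to radicals, the quantisation of Poisson
subvarieties commutes with degenerations of the subvariety and of the Lie bracket
over valuation rings. The main tool is a valuative criterion for nilpotency which
can be applied to a non-central element. As applications we quantise all Poisson
subvarieties of $\g^*$ for the standard star product, compatibly with the
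$\nu$-parity and with complex conjugation, and we show that the associated variety
of a prime ideal of $U(\g)$ is the asymptotic cone of the corresponding Poisson
subvariety.
\end{abstract}

\tableofcontents

\section{Introduction}

On a symplectic manifold the star products of Bayen, Flato, Fronsdal, Lichnerowicz
and Sternheimer \cite{BFFLS} are classified by a characteristic class. Deligne
\cite{Del} defined this class intrinsically. Neumaier \cite{Neu} identified it with
the class of Fedosov's construction \cite{Fed} and determined how it is constrained
by the parity $\nu\mapsto-\nu$ and by complex conjugation. A Poisson manifold is a
union of symplectic leaves, and it carries information which no class on a single
leaf records, namely which leaves lie in the closure of which families of leaves.
Kontsevich's theorem \cite{Kon} classifies star products in this case as well. It
does not say whether that information survives quantisation, that is, whether the
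ideals of the quantum algebra are arranged like the Poisson subvarieties.

The basic test case is the dual of a Lie algebra $\g$. Its standard star product
\cite{Gut} is polynomial in $\nu$ on polynomial functions and gives the enveloping
algebra $U(\g)$ at $\nu=1$. For semisimple $\g$ the answer is negative, as the
finite-dimensional representations of $\mathfrak{sl}_2$ show. For solvable $\g$,
Dixmier \cite{Dix66} attached a primitive ideal $I(\xi)$ to every $\xi\in\g^*$. This
defines the \emph{Dixmier map}
\[
  \g^*/G\longrightarrow\Prim U(\g),
\]
where $G$ is the adjoint algebraic group. The left-hand side carries the quotient of
the Zariski topology and the right-hand side the Jacobson topology. By the early
1970s the map was known to be surjective, continuous (Conze and Duflo \cite{CD}) and
injective (Rentschler \cite{Ren}); see \cite{BGR,Dix}. The conjecture that its
inverse is continuous dates from the same time.

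Conze \cite{Con} proved the conjecture for nilpotent $\g$. For general solvable $\g$
the best result known to us is due to Mathieu \cite{Mat}, who showed that the map is
bicontinuous on each piece of a finite decomposition. This leaves open how the
pieces are glued together. The analogous statement for the unitary dual of an
exponential Lie group is a theorem of Leptin and Ludwig \cite{LL}. The algebraic
conjecture has served as a model for conjectures on quantised coordinate rings
\cite{Goo}, and to our knowledge it has remained open.

We prove it in Theorem \ref{Homeo}. Our argument is an induction on the dimension in
which the Lie algebra is allowed to degenerate. The idea of letting the bracket vary
during the induction is that of Leptin and Ludwig. Here the parameter space is a
valuation ring, and the statement carried through the induction is Theorem
\ref{Main}: \emph{quantisation commutes with passing to the special fibre, up to
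radicals}. The difficulty is that an ideal could acquire extra components in the
special fibre which have no classical counterpart. To exclude them we fibre $\g^*$
by a linear function $y$ which spans an ideal modulo constants. In general $y$ is not
central, so one cannot simply give it a value. However, right multiplication by $y$
commutes with left multiplication by $U(\g)$. This is enough to carry out a version
of Chevalley's extension argument for valuations of the field $K(y)$, and over each
such valuation one is left with a Lie algebra of smaller dimension.

Section \ref{SecDix} recalls the Dixmier map and defines the reduction of ideals.
Section \ref{SecVal} contains the two new ingredients, a module attached to the
generic fibre of $y$ and the valuative criterion. The induction is carried out in
Section \ref{SecProof}. In Section \ref{SecStar} we return to star products and to
the two symmetries studied in \cite{Neu}. Appendix \ref{AppInd} proves a
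compatibility of the Dixmier map with induction and restriction, which belongs to
the classical theory.

{\bf Conventions:} All fields, including residue fields, have characteristic zero,
and $K^a$ is an algebraic closure of $K$. Ideals are two-sided unless stated
otherwise. A field counts as a valuation ring of rank zero; for valuations we refer
to \cite[Chapter VI]{ZS}. As in \cite{Neu}, a star commutator starts with $\nu$ times
the Poisson bracket, and complex conjugation sends $\nu$ to $-\nu$.

\section{The Dixmier Map and the Reduction of Ideals}\label{SecDix}

Let first $K$ be algebraically closed and $\g$ a finite-dimensional solvable Lie
algebra over $K$. Let $G$ be the smallest algebraic group of automorphisms of $\g$
whose Lie algebra contains $\ad\,\g$. It is connected, and a subspace of $U(\g)$ or
$S(\g)$ is stable under $G$ if and only if it is stable under $\ad\,\g$.

For a subalgebra $\h\subset\g$ let $\theta_\h$ be the automorphism of $U(\h)$ given by
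\[
  \theta_\h(w)=w-\tfrac12\operatorname{tr}\ad_{\g/\h}(w),\qquad w\in\h .
\]
The module \emph{induced} by an $\h$-module $M$ is $U(\g)\otimes_{U(\h)}M$, with the
action on $M$ twisted so that $\theta_\h(v)(1\otimes m)=1\otimes vm$ for
$v\in U(\h)$. If $J$ is the annihilator of $M$, the annihilator of the induced module
is
\[
  \ind_\h^\g J=\text{the largest ideal of $U(\g)$ contained in }U(\g)\,\theta_\h(J).
\]
Induction is transitive, and it commutes with intersections because $U(\g)$ is free
over $U(\h)$; see \cite[5.1, 5.2]{Dix}.

A \emph{polarisation} of $\xi\in\g^*$ is a subalgebra $\fb$ which is maximal isotropic
for the form $\xi([\cdot,\cdot])$. For a complete flag of ideals $\g_i$, the sum of
the radicals of this form on the $\g_i$ is a polarisation, called a Vergne
polarisation \cite[1.12]{Dix}. We write $M(\xi,\fb)$ for the module induced by the
character $\xi|_\fb$. We use the following known results; see
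\cite[6.1, 6.4, 3.1]{Dix}.

\begin{THEOREM}\label{Known}
\begin{enumerate}
\item[i)] The annihilator $I(\xi)$ of $M(\xi,\fb)$ does not depend on the
polarisation $\fb$. It is primitive, and every primitive ideal has this form.
\item[ii)] For every ideal $J\subset U(\g)$ the set $\{\xi: J\subset I(\xi)\}$ is
Zariski closed.
\item[iii)] The intersection of the primitive ideals containing an ideal $J$ is
nilpotent modulo $J$. We call it the radical $\sqrt J$.
\end{enumerate}
\end{THEOREM}

Since ideals are $G$-stable, $I(\xi)$ depends only on the orbit of $\xi$. We shall not
use the injectivity of the Dixmier map.

\begin{LEMMA}\label{Elem}
Let $\xi\in\g^*$.
\begin{enumerate}
\item[i)] If a subalgebra $\h$ is the orthogonal space $\fa^\perp$ of an isotropic
subspace $\fa$, then $I(\xi)=\ind_\h^\g I(\xi|_\h)$.
\item[ii)] If $\xi$ vanishes on an ideal $\fa$ of $\g$, then $I(\xi)$ is the inverse
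image of the corresponding ideal of $U(\g/\fa)$.
\item[iii)] If $z$ spans an ideal of $\g$ and $z-c\in I(\xi)$ with $c\in K$, then
$\xi(z)=c$. If $z$ is central, then $z-\xi(z)\in I(\xi)$.
\end{enumerate}
\end{LEMMA}
\begin{PROOF}
In i) a polarisation of $\xi|_\h$ contains $\fa$, so its orthogonal space lies in
$\h$ and it is a polarisation of $\xi$. In ii) every polarisation contains $\fa$, and
the two induced modules are the same. In iii) take the Vergne polarisation of a flag
starting with $Kz$. It contains $z$, and $\ad\,z$ is nilpotent, so $z$ acts on the
generator of $M(\xi,\fb)$ by $\xi(z)$.
\end{PROOF}

The next statement is proved in Appendix \ref{AppInd}.

\begin{PROPOSITION}\label{IndRes}
\begin{enumerate}
\item[i)] For every subalgebra $\h\subset\g$ and every $\xi'\in\h^*$ one has
$\ind_\h^\g I(\xi')=\bigcap_{\xi|_\h=\xi'}I(\xi)$.
\item[ii)] If $\h$ is an ideal of codimension one, then
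$I(\xi)\cap U(\h)\subset I(\xi|_\h)$ for all $\xi\in\g^*$.
\end{enumerate}
\end{PROPOSITION}

Now let $K$ be any field, and assume that $\g$ has a complete flag of ideals over
$K$. An \emph{invariant closed set} $Z$ is a Zariski closed subset of
$\g^*\otimes K^a$, defined over $K$, whose vanishing ideal $\fp(Z)\subset S(\g)$ is a
Poisson ideal. Equivalently, $Z$ is stable under $G$. We put
\[
  I(Z)=U(\g)\cap\bigcap_{\xi\in Z}I(\xi).
\]
This commutes with every field extension $K\subset K'$:
\begin{equation}\label{base}
  I(Z_{K'})=I(Z)\otimes K'.
\end{equation}
For $K'=K^a$ this is Galois descent. For an algebraically closed $K'\supset K^a$ it
follows from Theorem \ref{Known} ii), since $Z$ is dense in $Z_{K'}$. The general
case follows from these two.

Let $R$ be a valuation ring with fraction field $K$, maximal ideal $\fm$ and residue
field $\kappa$. A \emph{solvable Lie algebra over $R$} is a Lie algebra $\g$ which is
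a free $R$-module of finite rank and for which $\g_K$ has a complete flag of ideals.
A subspace of $\g_K$ meets $\g$ in a direct summand, so $\g_\kappa$ has such a flag
too.

\begin{DEFINITION}
For a subspace $J\subset U(\g_K)$ let $\red J$ be the image of $J\cap U(\g)$ in
$U(\g_\kappa)$, and likewise for subspaces of $S(\g_K)$. The \emph{special fibre}
$Z_0\subset\g_\kappa^*\otimes\kappa^a$ of an invariant closed set $Z$ over $K$ is the
zero set of $\red\fp(Z)$.
\end{DEFINITION}

The set $Z_0$ is again invariant, and $\red J_1\cdot\red J_2\subset\red(J_1J_2)$. If
$R'$ is a valuation ring dominating $R$, then
$\red(J\otimes K')=(\red J)\otimes\kappa'$, because $U(\g)/(J\cap U(\g))$ is torsion
free and hence flat over $R$. Our aim is the implication
\begin{equation}\label{star}
  \red I(Z)\subset I(\eta)\quad\Longrightarrow\quad\eta\in Z_0
  \qquad\text{for all }\eta\in\g_\kappa^*\otimes\kappa^a .
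\end{equation}

During the induction constants will appear in the brackets. We therefore call $\g$
\emph{pointed} if a central element $e$ is given such that $Re$ is a direct summand.
For pointed $\g$ we only consider sets $Z\subset\{\xi(e)=1\}$, so that
$e-1\in I(Z)$. Passing from $\g$ to $\g\oplus Re$ shows that no generality is lost.
We denote by $\mathbf T(n)$ the following assertion:
\begin{quote}
Implication (\ref{star}) holds for all valuation rings $R$ of finite rank, all
pointed solvable Lie algebras over $R$ of rank at most $n+1$, and all $Z$.
\end{quote}

\begin{LEMMA}\label{Simple}
\begin{enumerate}
\item[i)] If (\ref{star}) holds for $Z$, then a power of $I(Z_0)$ lies in
$\red I(Z)$.
\item[ii)] In proving (\ref{star}) for valuation rings of a given rank one may assume
that $K$ is algebraically closed and $Z$ is irreducible.
\item[iii)] Let $Z$ annihilate an ideal $Rz$ of $\g$ such that $Re\oplus Rz$ is a
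direct summand. Then (\ref{star}) for $\g/Rz$ implies (\ref{star}) for $\g$.
\end{enumerate}
\end{LEMMA}
\begin{PROOF}
By (\ref{star}) and Theorem \ref{Known} i), every primitive ideal over $\kappa^a$
containing $\red I(Z)$ contains $I(Z_0)$. So i) follows from Theorem \ref{Known}
iii).

For ii) extend the valuation to $K^a$, which does not change its rank, and use
(\ref{base}). The irreducible components $Z_i$ of $Z$ are invariant. The product of
the $\red I(Z_i)$ lies in $\red I(Z)$, so the prime ideal $I(\eta)$ contains one of
them. Moreover $(Z_i)_0\subset Z_0$.

In iii) we have $z\in I(Z)$, hence $\eta(z)=0$ by Lemma \ref{Elem} iii). Thus $I(Z)$,
$\fp(Z)$, their reductions and $I(\eta)$ are all inverse images from the quotient.
\end{PROOF}

\section{The Generic Fibre and a Valuative Criterion}\label{SecV}\label{SecVal}

In this section $K$ is algebraically closed, and $\g$ is a pointed solvable Lie
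algebra over $R$ of rank at least two. We choose $y\in\g$ such that
$\fa=Re\oplus Ry$ is an ideal and a direct summand. Then $\fa$ is abelian, and there
are linear forms $\alpha,\beta$ on $\g$ with
\begin{equation}\label{alphabeta}
  [w,y]=\alpha(w)\,y+\beta(w)\,e,\qquad w\in\g .
\end{equation}
The form $\alpha$ vanishes on $[\g,\g]$. Let $Z$ be an irreducible invariant closed
set on which $y$ is \emph{not constant}. We introduce an indeterminate $s$ and put
\[
  F=K(s),\qquad \lambda=s\alpha+\beta,\qquad \h=\ker\lambda\subset\g_F,\qquad
  \theta=\theta_\h .
\]
The space $\h$ is the normaliser of the line spanned by $y-se$. It is therefore a
subalgebra of codimension at most one, it contains $e$ and $y$, and $y-se$ spans an
ideal in it.

Consider the fibre $Z^s=\{\xi\in Z_{F^a}:\xi(y)=s\}$, and let $Y$ be its image under
restriction to $\h$. Since $(\ad\,y)^2=0$, we have
$\xi\circ\exp(c\,\ad\,y)=\xi-c\lambda$ for $\xi\in Z^s$. Hence
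\begin{equation}\label{sat}
  Z^s=\{\xi:\ \xi|_\h\in Y\}.
\end{equation}
In particular $Y$ is an invariant closed set for $\h$, defined over $F$, and it
annihilates $y-se$. For $\xi\in Z^s$ the orthogonal space of $\fa$ is $\h$, so
$I(\xi)=\ind_\h^\g I(\xi|_\h)$ by Lemma \ref{Elem} i).

We define the left $U(\g_F)$-module
\[
  E=U(\g_F)\big/U(\g_F)\,\theta(I(Y))
\]
and write $\one$ for the class of $1$. Since $\theta$ fixes $e$ and $y$, we have
$y\one=s\one$. Therefore
\begin{equation}\label{right}
  s\cdot u\one=uy\,\one\qquad\text{for all }u\in U(\g_F).
\end{equation}
Thus the scalar $s$ acts as right multiplication by $y$.

\begin{LEMMA}\label{Ann}
If $u\in U(\g_K)$ satisfies $u\one=0$, then $u\in I(Z)$.
\end{LEMMA}
\begin{PROOF}
Let $J$ be the left ideal of all such $u$. An element $\gamma\in G(K)$ fixes $e$ and
satisfies $\gamma y=ay+be$ with $a\neq0$. Extend $\gamma$ to a semilinear
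automorphism of $\g_F$ by $s\mapsto as+b$. The extension maps $y-se$ to $a(y-se)$ and
preserves $\fp(Z)\otimes F$. So it preserves $\h$, $Y$ and the left ideal defining
$E$. Hence $J$ is stable under $G(K)$, thus under $\ad\,\g_K$, and $J$ is a two-sided
ideal.

For $\xi\in Z^s$ the two-sided ideal $J\otimes F^a$ lies in
$U(\g_{F^a})\theta(I(\xi|_\h))$, hence in $\ind_\h^\g I(\xi|_\h)=I(\xi)$. The set of
all $\xi$ over $F^a$ with $J\subset I(\xi)$ is stable under $\mathrm{Aut}(F^a/K)$,
and this group moves $s$ to any element of $F^a\setminus K$. So the set contains all
$\xi\in Z_{F^a}$ with $\xi(y)\notin K$. These points are dense in $Z_{F^a}$, because
$Z$ is irreducible and $y$ is not constant on it. Theorem \ref{Known} ii) and
(\ref{base}) now give $J\subset I(Z)$.
\end{PROOF}

We call a valuation ring $O$ of $F$ \emph{admissible} if it contains $R[s]$ and
dominates $R$. Its rank exceeds that of $R$ by at most one. Write $\fm_O$ and
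$\kappa_O$ for its maximal ideal and residue field. The subalgebra
$\h_O=\h\cap\g_O$ is a direct summand of $\g_O$. Its reduction $\bar\h$ is therefore a
subalgebra of $\g_{\kappa_O}$ of codimension at most one, and $\theta$ reduces to
$\theta_{\bar\h}$. Let $Y_0$ be the special fibre of $Y$ with respect to $\h_O$.

\begin{LEMMA}\label{Class}
Let $O$ be admissible and let $\eta$ be a linear form on $\g_{\kappa_O^a}$ with
$\eta|_{\bar\h}\in Y_0$. Then $\red\fp(Z)$ vanishes at $\eta$.
\end{LEMMA}
\begin{PROOF}
Let $\varphi\in\fp(Z)\cap S(\g)$. If $\h=\g_F$, then $\varphi\in\fp(Y)$. Otherwise
write $\g_O=\h_O\oplus Ox$ and $\varphi=\sum_ix^i\varphi_i$ with
$\varphi_i\in S(\h_O)$. By (\ref{sat}) every $\varphi_i$ lies in $\fp(Y)$. In both
cases the reduction of $\varphi$ vanishes at $\eta$.
\end{PROOF}

We come to the valuative criterion. Its proof uses nothing about $E$ except that the
actions of $U(\g)$ and $F$ commute. For a ring $S$ with $R[s]\subset S\subset F$ put
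\[
  \Lambda_S=S\cdot U(\g)\one\subset E .
\]

\begin{PROPOSITION}\label{Val}
Let $R$ have rank one. Let $N\subset U(\g)$ be an ideal all of whose powers are
finitely generated left ideals. Suppose that for every admissible $O$ there is a $k$
with $N^k\one\subset\fm_O\Lambda_O$. Then $N^k\one\subset\fm\,U(\g)\one$ for some
$k$.
\end{PROPOSITION}
\begin{PROOF}
Call $S$ \emph{good} if $N^k\one\subset\fm\Lambda_S$ for some $k$. By finite
generation we then have $N^k\one\subset\mu\Lambda_S$ for a single non-zero
$\mu\in\fm$. By (\ref{right}) we have $\Lambda_{R[s]}=U(\g)\one$, so we must show that
$R[s]$ is good. We shall repeatedly use the equality $N^k\Lambda_S=S\cdot N^k\one$,
which holds because $N$ is two-sided.

We claim that \emph{$S$ is good whenever $S[z]$ and $S[z^{-1}]$ are good for some
$z\in F^\times$}. By finite generation there are $k$, $m$ and $\mu\in\fm$ with
\[
  N^k\one\subset\mu\sum_{i=0}^m z^i\Lambda_S
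  \qquad\text{and}\qquad
  N^k\one\subset\mu\sum_{i=0}^m z^{-i}\Lambda_S .
\]
Put $\Lambda=\sum_{|j|\le m}z^j\Lambda_S$. Apply the first inclusion to the summands
with $j\le0$ and the second to those with $j\ge0$. This gives
$N^k\Lambda\subset\mu\Lambda$, hence $N^{kl}\Lambda\subset\mu^l\Lambda$ for all $l$.

Write $z=f/g$, where $f,g\in R[s]$ are coprime in $K[s]$. Then
$(fg)^m\Lambda=\mathfrak j\Lambda_S$, where $\mathfrak j\subset R[s]$ is the ideal
generated by the $f^ig^{2m-i}$ with $0\le i\le2m$. Since $f^{2m}$ and $g^{2m}$ are
coprime in $K[s]$, the ideal $\mathfrak j$ contains a non-zero $b\in R$. Therefore
\[
  b\,N^{kl}\one\subset N^{kl}\,\mathfrak j\Lambda_S
  \subset\mu^l\,\mathfrak j\Lambda_S\subset\mu^l\Lambda_S .
\]
As $R$ has rank one, $\mu^l/b\in\fm$ for large $l$. This proves the claim.

Suppose now that $R[s]$ is not good. By finite generation, the union of a chain of
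rings which are not good is not good. Zorn's lemma gives a maximal ring $O$ which is
not good. By the claim, $O$ contains $z$ or $z^{-1}$ for every $z\in F^\times$, so it
is a valuation ring of $F$. Moreover $\fm O\neq O$, since otherwise $O$ would be
good. Hence $O$ is admissible.

By hypothesis and finite generation, $N^k\Lambda_O\subset t\Lambda_O$ for some $k$ and
some non-zero $t\in\fm_O$. The larger ring $O[t^{-1}]$ is good, so
$N^l\one\subset\mu t^{-j}\Lambda_O$ for some $l$, $j$ and $\mu\in\fm$. Then
\[
  N^{kj+l}\one\subset\mu t^{-j}N^{kj}\Lambda_O\subset\mu\Lambda_O .
\]
So $O$ is good, which is a contradiction.
\end{PROOF}

\begin{REMARK}
The valuation $O$ really affects the smaller Lie algebra. Take $[w,y]=y$, $[w,x]=-x$
and $[x,y]=be$ with $0\neq b\in\fm$. Then $\h$ is spanned by $e$, $y$ and $bw-sx$. In
$\bar\h$ the last vector becomes $x$, or $w$, or a combination of both, according to
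whether $b/s$ lies in $\fm_O$, $s/b$ lies in $\fm_O$, or neither. Proposition
\ref{Val} treats all these degenerations at once.
\end{REMARK}

\section{Proof of Bicontinuity}\label{SecProof}

The assertion $\mathbf T(0)$ is trivial, since $Z$ is then empty or a point. We fix
$n\ge1$ and assume $\mathbf T(n-1)$. Let $\g$ be pointed of rank $n+1$, and let $\eta$
satisfy
\begin{equation}\label{hyp}
  \red I(Z)\subset I(\eta).
\end{equation}
Then $\eta(e)=1$ by Lemma \ref{Elem} iii). We have to show $\eta\in Z_0$. By Lemma
\ref{Simple} ii) we take $K$ algebraically closed and $Z$ irreducible, and we choose
$y$ as in Section \ref{SecVal}.

Suppose first that $y$ has a constant value $c\in K$ on $Z$. Since $Z$ is invariant,
(\ref{alphabeta}) gives $c\alpha+\beta=0$. So $y-ce$ spans an ideal of $\g_K$ which is
annihilated by $Z$, and $y-c\in I(Z)$. If $c\notin R$, then $1-c^{-1}y\in I(Z)$
reduces to $1$, contrary to (\ref{hyp}). If $c\in R$, we conclude by Lemma
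\ref{Simple} iii) and $\mathbf T(n-1)$.

From now on $y$ is not constant on $Z$, and we use the notation of Section
\ref{SecVal}. The set $Y$ annihilates the ideal spanned by $y-se$. So by
$\mathbf T(n-1)$ and Lemma \ref{Simple} iii),
\begin{equation}\label{IH}
  \text{(\ref{star}) holds for $\h_O$ and $Y$, for every admissible $O$.}
\end{equation}
We proceed according to the rank of $R$.

\begin{PROPOSITION}\label{Rank0}
Implication (\ref{star}) holds for pointed $\g$ of rank $n+1$ if $R=K$ is a field.
\end{PROPOSITION}
\begin{PROOF}
Suppose that $I(Z)\subset I(\eta)$ and $\eta\notin Z$. Put $c=\eta(y)$, and let $O$ be
the localisation of $K[s]$ at $(s-c)$. This ring is admissible and has residue field
$K$. Put $\eta'=\eta|_{\bar\h}$. By Lemma \ref{Class} we have $\eta'\notin Y_0$. By
(\ref{IH}) there is a $v\in I(Y)\cap U(\h_O)$ whose reduction $\bar v$ does not lie in
$I(\eta')$.

After multiplying $v$ by a unit of $O$ we may write $\theta(v)=\sum_iu_is^i$ with
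$u_i\in U(\g)$. Put
\[
  u=\sum_iu_iy^i\in U(\g).
\]
By (\ref{right}) we have $u\one=\theta(v)\one=0$, so $u\in I(Z)$ by Lemma \ref{Ann}.
On the other hand
\begin{equation}\label{congr}
  u\equiv\theta_{\bar\h}(\bar v)\quad\text{modulo }U(\g)(y-c).
\end{equation}
We show that $u\notin I(\eta)$, which is the desired contradiction.

Assume first that $c\alpha+\beta\neq0$, or that $\alpha=\beta=0$. Then
$\bar\h=\ker(c\alpha+\beta)$ is the orthogonal space of $\fa$ with respect to $\eta$.
By Lemma \ref{Elem} i), $I(\eta)$ is the annihilator of the module induced by
$M=M(\eta',\fb)$, where $\fb$ is a polarisation of $\eta'$. The element $y-ce$ spans
an ideal of $\bar\h$ on which $\eta'$ vanishes, so $y-c$ annihilates $1\otimes M$. By
(\ref{congr}) we get $u(1\otimes m)=1\otimes\bar vm$, and this is non-zero for some
$m\in M$.

In the remaining case $c\alpha+\beta=0$ and $\alpha\neq0$. Then
$\lambda=(s-c)\alpha$, so $\bar\h=\ker\alpha$ is an ideal of codimension one and
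$\theta_{\bar\h}$ is the identity. Now $y-ce$ spans an ideal of $\g$ on which $\eta$
vanishes, so $y-c\in I(\eta)$. By (\ref{congr}) we have $u\equiv\bar v$ modulo
$I(\eta)$, and $\bar v\notin I(\eta)$ by Proposition \ref{IndRes} ii).
\end{PROOF}

\begin{PROPOSITION}\label{Rank1}
Implication (\ref{star}) holds for pointed $\g$ of rank $n+1$ if $R$ has rank one.
\end{PROPOSITION}
\begin{PROOF}
It suffices to prove $I(Z_0)\subset I(\eta)$, for then Proposition \ref{Rank0},
applied to $\g_\kappa$, gives $\eta\in Z_0$. Let $\bar u\in I(Z_0)$. Choose a lift
$u\in U(\g)$, and let $N$ be the ideal generated by $u$.

We first check the finiteness hypothesis of Proposition \ref{Val}. Let $V$ be the
$R$-submodule generated by $u$ under $\ad\,\g$. It lies in a step of the standard
filtration of $U(\g)$, which is a free $R$-module of finite rank. On this step
$\ad\,w$ satisfies a monic equation over $R$ for each $w\in\g$. So by the
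Poincar\'e--Birkhoff--Witt theorem $V$ is finitely generated. Since
$N=U(\g)V=VU(\g)$, each power $N^k=U(\g)V^k$ is a finitely generated left ideal.

Let $O$ be admissible, and let $\bar N$ be the ideal generated by $\bar u$ in
$U(\g_{\kappa_O})$. We extend scalars to $\kappa_O^a$. By (\ref{base}), $\bar N$ lies
in $I(\zeta)$ for every zero $\zeta$ of $\red\fp(Z)$ over this field. By Lemma
\ref{Class} these zeros include all extensions of the points of $Y_0$. Proposition
\ref{IndRes} i) then gives
\[
  \bar N\subset\ind_{\bar\h}^{\g}I(Y_0)
  \subset U(\g_{\kappa_O^a})\,\theta_{\bar\h}(I(Y_0)).
\]
As $\bar N$ is two-sided, induction on $k$ shows that
$\bar N^k\subset U(\g_{\kappa_O^a})\,\theta_{\bar\h}(I(Y_0)^k)$. By (\ref{IH}) and
Lemma \ref{Simple} i), we have $I(Y_0)^k\subset\red I(Y)$ for some $k$. The resulting
inclusion $\bar N^k\subset U(\g_{\kappa_O^a})\,\theta_{\bar\h}(\red I(Y))$ descends to
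$\kappa_O$. It says that
\[
  N^k\subset U(\g_O)\,\theta\big(I(Y)\cap U(\h_O)\big)+\fm_OU(\g_O).
\]
Applying this to $\one$ we obtain $N^k\one\subset\fm_O\Lambda_O$.

Proposition \ref{Val} now yields $u^k\one\in\fm\,U(\g)\one$, and indeed
$N^k\one\subset\fm\,U(\g)\one$, for some $k$. By Lemma \ref{Ann} this means
\[
  N^k\subset\big(I(Z)\cap U(\g)\big)+\fm\,U(\g).
\]
So the $k$-th power of the ideal generated by $\bar u$ lies in
$\red I(Z)\subset I(\eta)$. Since $I(\eta)$ is prime, $\bar u\in I(\eta)$.
\end{PROOF}

\begin{PROPOSITION}\label{RankR}
Implication (\ref{star}) holds for pointed $\g$ of rank $n+1$ over every valuation
ring of finite rank.
\end{PROPOSITION}
\begin{PROOF}
We use induction on the rank $r$ of $R$ and may assume $r\ge2$. Let $\fq$ be the
smallest non-zero prime ideal of $R$. Then $R_1=R_\fq$ has rank one, and $R_2=R/\fq$
is a valuation ring of rank $r-1$ of the residue field of $R_1$. Let $\red_1$ and
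$\red_2$ be the corresponding reductions. Since $R$ is the inverse image of $R_2$ in
$R_1$, we have $\red=\red_2\circ\red_1$.

Let $Z_1$ be the special fibre of $Z$ with respect to $R_1$. By Proposition
\ref{Rank1} and Lemma \ref{Simple} i), $I(Z_1)^k\subset\red_1I(Z)$ for some $k$. Hence
\[
  (\red_2I(Z_1))^k\subset\red I(Z)\subset I(\eta),
\]
and so $\red_2I(Z_1)\subset I(\eta)$. By induction on the rank, $\eta$ is a zero of
$\red_2\fp(Z_1)$. This ideal contains $\red_2\red_1\fp(Z)=\red\fp(Z)$, so
$\eta\in Z_0$.
\end{PROOF}

Thus $\mathbf T(n)$ holds for all $n$, and we arrive at our main results.

\begin{THEOREM}\label{Main}
Let $\g$ be a solvable Lie algebra over a valuation ring $R$ of finite rank with
residue characteristic zero. For every invariant closed set $Z$ over the fraction
field of $R$ and every $\eta\in\g_\kappa^*\otimes\kappa^a$ one has
\[
  \red I(Z)\subset I(\eta)\quad\Longleftrightarrow\quad\eta\in Z_0 .
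\]
Consequently, over $\kappa^a$,
\begin{equation}\label{maineq}
  \sqrt{\red I(Z)}=I(Z_0).
\end{equation}
\end{THEOREM}
\begin{PROOF}
The implication from left to right has just been proved. For the converse we may
assume that $K$ is algebraically closed. Let $\eta\in Z_0$. It defines a maximal
ideal $\mathfrak n$ of $B=S(\g)/(\fp(Z)\cap S(\g))$. Choose a minimal prime ideal
$\fq\subset\mathfrak n$. As $B$ is torsion free over $R$, we have $\fq\cap R=0$. Let
$R'$ be a valuation ring with algebraically closed fraction field $K'$ which
dominates the local domain $(B/\fq)_{\mathfrak n}$. We obtain a point $\xi\in Z_{K'}$
which takes values in $R'$ on $\g$ and reduces to $\eta$.

Let $\fb$ be a polarisation of $\xi$, and let $\bar\fb$ be the reduction of
$\fb\cap\g_{R'}$. The ideal $I(Z)$ annihilates $M(\xi,\fb)$. By the
Poincar\'e--Birkhoff--Witt theorem, the $U(\g_{R'})$-submodule spanned by the
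generator reduces to the module induced by the character $\eta|_{\bar\fb}$. Hence
\[
  \red I(Z)\subset\ind_{\bar\fb}^{\g}I(\eta|_{\bar\fb})\subset I(\eta)
\]
by Proposition \ref{IndRes} i). Finally, (\ref{maineq}) follows from Theorem
\ref{Known} i).
\end{PROOF}

\begin{THEOREM}\label{Homeo}
Let $\g$ be a finite-dimensional solvable Lie algebra over an algebraically closed
field of characteristic zero. Then the Dixmier map $\g^*/G\to\Prim U(\g)$ is a
homeomorphism. Moreover $\fp(Z)\mapsto I(Z)$ is an isomorphism of ordered sets from
the radical Poisson ideals of $S(\g)$ onto the semiprime ideals of $U(\g)$. It
restricts to a homeomorphism from the Poisson prime spectrum of $S(\g)$ onto the
prime spectrum of $U(\g)$.
\end{THEOREM}
\begin{PROOF}
For a field, Theorem \ref{Main} reads
\[
  Z=\{\eta: I(Z)\subset I(\eta)\}\qquad\text{for every invariant closed set }Z .
\]
If $I(\xi)=I(\eta)$, this shows that the orbits of $\xi$ and $\eta$ have the same
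closure. Since each orbit is open in its closure, they coincide. So the Dixmier map
is injective, and by the displayed formula it is closed. It is surjective and
continuous by Theorem \ref{Known}. Hence it is a homeomorphism.

Semiprime ideals of $U(\g)$ are intersections of primitive ideals, so they correspond
to the closed subsets of $\Prim U(\g)$. Radical Poisson ideals correspond to the
closed subsets of $\g^*/G$. On both sides the prime ideals correspond to the
irreducible closed sets, and the topologies are defined by inclusions of these
ideals. The remaining assertions follow.
\end{PROOF}

\section{Ideals of the Star Product, Parity and Complex Conjugation}\label{SecStar}

Let $\g$ be a complex solvable Lie algebra, and let $\g_\nu$ be $\g[\nu]$ with the
bracket $\nu[\cdot,\cdot]$. Symmetrisation identifies $U(\g_\nu)$ with $S(\g)[\nu]$
and defines the standard star product $\star$ on $\g^*$ \cite{Gut}. We put
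\[
  \mathcal A=(S(\g)[\nu],\star),\qquad
  \mathcal A_c=\mathcal A/(\nu-c)\quad\text{for }c\in\mathbb C .
\]
An invariant closed set $Z\subset\g^*$ is also invariant for the brackets
$c[\cdot,\cdot]$ and $\nu[\cdot,\cdot]$. It therefore defines an ideal
$I_c(Z)\subset\mathcal A_c$ and an ideal $I_\nu(Z)$ of
$\mathcal A\otimes\mathbb C(\nu)$. Note that $I_0(Z)=\fp(Z)$. We call
\[
  \mathcal Q(Z)=\mathcal A\cap I_\nu(Z)
\]
the \emph{quantisation} of $Z$. By construction $\mathcal A/\mathcal Q(Z)$ is flat
over $\mathbb C[\nu]$. The next statement shows that this flat family has the right
support at every value of $\nu$, however singular $Z$ may be.

\begin{PROPOSITION}\label{Family}
For every $c\in\mathbb C$ the image of $\mathcal Q(Z)$ in $\mathcal A_c$ has radical
$I_c(Z)$. In particular, the classical limit of $\mathcal Q(Z)$ has zero set exactly
$Z$. For $c\neq0$ every semiprime ideal of $\mathcal A_c$ arises in this way from
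exactly one $Z$, and
\[
  \sqrt{I_c(Z_1)+I_c(Z_2)}=I_c(Z_1\cap Z_2).
\]
\end{PROPOSITION}
\begin{PROOF}
Apply Theorem \ref{Main} to $\g_\nu$ over the localisation of $\mathbb C[\nu]$ at
$(\nu-c)$. The special fibre of $Z$ is $Z$, and $\red I_\nu(Z)$ is the image of
$\mathcal Q(Z)$. The last two statements follow from Theorem \ref{Homeo}.
\end{PROOF}

A different degeneration gives the associated varieties. Here $\gr$ refers to the
standard filtrations, so that the zero set of $\gr\fp(Z)$ is the asymptotic cone of
$Z$.

\begin{COROLLARY}
For every invariant closed set $Z\subset\g^*$ one has
$\sqrt{\gr I(Z)}=\sqrt{\gr\fp(Z)}$.
\end{COROLLARY}
\begin{PROOF}
Let $R$ be the localisation of $\mathbb C[\nu]$ at $(\nu)$. Apply Theorem \ref{Main}
to the Lie algebra $\nu\g_R\subset\g\otimes\mathbb C(\nu)$, whose special fibre is
abelian. Its enveloping algebra and its symmetric algebra are the localised Rees
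algebras of $U(\g)$ and $S(\g)$. So for a subspace $J$ of either algebra the reduction
of $J\otimes\mathbb C(\nu)$ is $\gr J$.
\end{PROOF}

We turn to the two symmetries considered in \cite{Neu}. The parity $\Pa$ is the
identity on $S(\g)$ and sends $\nu$ to $-\nu$. If $\g$ is the complexification of a
real Lie algebra, then $\Co$ denotes complex conjugation on $S(\g)$, extended by
$\Co\nu=-\nu$. Both are anti-automorphisms of $\mathcal A$, so $\star$ is of Weyl type
in the terminology of \cite{Neu}. We use Duflo's theorem \cite{Duf} that twisted
induction of ideals commutes with the principal anti-automorphism $w\mapsto-w$ of the
enveloping algebra. In particular this anti-automorphism maps $I(\xi)$ to $I(-\xi)$.

\begin{PROPOSITION}
\begin{enumerate}
\item[i)] One has $\Pa\,\mathcal Q(Z)=\mathcal Q(Z)$.
\item[ii)] If $\g$ is the complexification of a real Lie algebra, then
$\Co\,\mathcal Q(Z)=\mathcal Q(\overline Z)$, where $\overline Z$ is the complex
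conjugate of $Z$.
\item[iii)] In the situation of ii) let $\hbar\neq0$ be real. Then $\Co$ makes
$\mathcal A_{\mathrm i\hbar}$ a ${}^*$-algebra. Its semiprime ${}^*$-ideals form an
ordered set isomorphic to that of the radical Poisson ideals of the real symmetric
algebra.
\end{enumerate}
\end{PROPOSITION}
\begin{PROOF}
The map $w\mapsto-w$, $\nu\mapsto-\nu$ is a semilinear automorphism of $\g_\nu$. It
sends $I_\nu(Z)$ to $I_\nu(-Z)$. Its composition with the principal anti-automorphism
is $\Pa$, which proves i). The map $\Co\Pa$ comes from a semilinear automorphism of
$\g_\nu$ which sends $Z$ to $\overline Z$, and this proves ii). Finally, $\Co$
preserves the ideal $(\nu-\mathrm i\hbar)$. By ii) and Proposition \ref{Family} it
maps $I_{\mathrm i\hbar}(Z)$ to $I_{\mathrm i\hbar}(\overline Z)$. By Theorem
\ref{Homeo} these two ideals coincide if and only if $Z=\overline Z$.
\end{PROOF}

\appendix
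\section{Induction and Restriction}\label{AppInd}

We prove Proposition \ref{IndRes}. The method is the usual reduction to the
stabiliser of a linear form on an ideal; compare \cite{BGR} and
\cite[Chapter 6]{Dix}.

\begin{PROOF}
Adding the members of a flag of ideals to $\h$ gives a chain of subalgebras from $\h$
to $\g$ with steps of codimension at most one. Induction is transitive and commutes
with intersections, so in i) we may assume that $\h$ has codimension one.

Let $\fc$ be the largest ideal of $\g$ contained in $\h$. A one-dimensional ideal of
$\g/\fc$ is a complement to $\h/\fc$, and $\h/\fc$ acts faithfully on it. So either
$\fc=\h$, or $\g/\fc$ is the non-abelian Lie algebra of dimension two and $\h/\fc$ is
a complement to its derived algebra.

Put $\zeta=\xi'|_\fc$ and $\fl=\{w\in\g:\zeta([w,\fc])=0\}$. Let $\fb\subset\fc$ be
the Vergne polarisation of $\zeta$ for a flag in $\fc$ consisting of ideals of $\g$.
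By the Jacobi identity $\fl$ normalises $\fb$. Hence $\fq=\fb+\fl$ is a subalgebra
with
\[
  [\fq,\fb]\subset\fb\cap\ker\zeta,\qquad \fq\cap\fc=\fb .
\]
For every extension $\xi$ of $\zeta$ to $\g$ we have $\fq=\fb^\perp$. Indeed, if
$w\in\fb^\perp$, then $\zeta([w,\cdot])$ is a linear form on $\fc$ which vanishes on
$\fb$. It therefore equals $\zeta([w',\cdot])$ for some $w'\in\fb$, and
$w-w'\in\fl$. With $\fq'=\fq\cap\h$, Lemma \ref{Elem} i) gives
\begin{equation}\label{mackey}
  I(\xi)=\ind_\fq^\g I(\xi|_\fq),\qquad I(\xi')=\ind_{\fq'}^\h I(\xi'|_{\fq'}).
\end{equation}

If $\fq\subset\h$, then (\ref{mackey}) shows that $I(\xi)=\ind_\h^\g I(\xi')$ for
every extension $\xi$ of $\xi'$, and i) follows. Otherwise $\fq+\h=\g$, and the
extensions of $\xi'$ to $\g$ correspond bijectively to those of $\xi'|_{\fq'}$ to
$\fq$. By (\ref{mackey}) it suffices to prove i) for the pair $\fq'\subset\fq$.

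The Lie algebra $\fq/\fb$ embeds in $\g/\fc$, so $H^2(\fq/\fb,K)=0$. Thus its central
extension $\fq/(\fb\cap\ker\zeta)$ splits, and $\zeta|_\fb$ extends to a character of
$\fq$. Twisting by this character we may assume $\zeta|_\fb=0$, and then we may divide
by $\fb$. Two cases remain.
\begin{itemize}
\item $\fq=Kx$ and $\fq'=0$. Both sides of i) are the zero ideal of $K[x]$.
\item $\fq=Kw\oplus Kx$ with $[w,x]=x$ and $\fq'=Kw$. Every non-zero ideal of $U(\fq)$
contains a power of $x$. The element $x$ acts injectively on every module induced by
a character of $Kw$, and also on $M(\xi,Kx)$ whenever $\xi(x)\neq0$. So both sides of
i) are again zero.
\end{itemize}

For ii) we take $\xi'=\xi|_\h$, and now $\fc=\h$. If $\fq\subset\h$, then
$I(\xi)=\ind_\h^\g I(\xi')\subset U(\g)I(\xi')$, and this left ideal meets $U(\h)$ in
$I(\xi')$. Otherwise $\fq/\fb$ has dimension one, so $\fq$ is a polarisation of $\xi$
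and $\g/\fq\cong\h/\fb$. Then the restriction of $M(\xi,\fq)$ to $\h$ is
$M(\xi',\fb)$, and ii) follows.
\end{PROOF}

\end{document}
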